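\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tr}{Tr}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\begin{document}

\title[The cubic half-wave equation in the plane]{Global solutions and energy cascade for the\\ cubic half-wave equation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study small, smooth and localized solutions of the energy-critical half-wave equation $i\partial_tu-|D|u=\pm|u|^2u$ in $2+1$ dimensions. The nonlinearity is long range, and the available theory gave only almost global existence. We prove, without symmetry assumptions, that these solutions are global and decay at the linear rate. Along the light cone they follow, in logarithmic time, the cubic Szeg\H{o} equation on the line, and every small regular solution of this asymptotic system occurs. As a consequence, for a dense set of small data a fixed amount of energy escapes to infinite frequency, and a generic small solution is unbounded in every Sobolev space above the energy space.
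\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the long time behavior of small solutions of the cubic half-wave equation
\begin{equation}\label{HW}
i\partial_tu-|D|u=\mu|u|^2u,\qquad u(0)=u_0,\qquad (t,x)\in\R\times\R^2,
\end{equation}
where $|D|=\sqrt{-\Delta}$ and $\mu\in\{+1,-1\}$. The flow conserves the $L^2$ norm and the energy
\[
E(u)=\frac12\int_{\R^2}|\xi|\,|\wh u(\xi)|^2\,d\xi+\frac\mu4\int_{\R^2}|u|^4\,dx .
\]
The scaling symmetry $u\mapsto\lambda^{1/2}u(\lambda t,\lambda x)$ preserves $E$, so the equation is energy-critical.

\subsubsection*{Background: the critical power}
Free waves in the plane decay like $t^{-1/2}$. The potential $|u|^2$ in \eqref{HW} is therefore of size $t^{-1}$ and just fails to be integrable in time. For nonlinearities of degree $p>3$, Hidano and Wang \cite{HiWa} proved that small radial data give global solutions. For $p=3$ and radial data of size $\e$ they obtained existence up to time $\exp(c\e^{-2})$. They also showed that this time is optimal for the nonlinearity $i|\mathrm{Re}\,u|^3$. Any improvement for \eqref{HW} must thus use the precise form of the equation. Smallness of the energy alone does not imply dispersion: in the focusing case Bellazzini, Georgiev, Lenzmann and Visciglia \cite{BGLV} found traveling waves with arbitrarily small $\dot H^{1/2}$ norm.

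\subsubsection*{Background: growth of Sobolev norms}
Bourgain \cite{Bou} asked whether a solution of a defocusing Schr\"odinger equation can send energy to higher and higher frequencies, so that its high Sobolev norms are unbounded. Half-wave equations have become a main testing ground for this question because of their relation to the cubic Szeg\H{o} equation
\begin{equation}\label{Sz}
i\partial_sw=\mu\,\Pi(|w|^2w),
\end{equation}
where $\Pi$ is the projection on nonnegative frequencies in one variable. G\'erard and Grellier \cite{GG1} introduced \eqref{Sz} on the circle, found its Lax pair, and later proved that generic orbits are unbounded \cite{GG3}. On the line, Pocovnicu \cite{Po1,Po2} developed the theory and found an unbounded rational solution, and G\'erard and Pushnitski \cite{GP1} proved that unbounded orbits are generic.

For the half-wave equation in one dimension, \eqref{Sz} is a good approximation on long but finite time intervals \cite{GG2,Po3}; see also \cite{GLPR}. Unbounded orbits in one dimension were recently constructed by Chen \cite{Ch2,Ch3}. In \cite{Ch2} he shows that generic data in $H^\infty(\R)$ exceed $(\log t)^\beta$ in $H^\sigma$ along a sequence of times, for $\beta<(2\sigma-1)/(4\sigma-1)$. That proof places packets farther and farther apart, and it does not give localized data. Another route, due to Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV}, is modified scattering to a resonant system on a product space. Xu \cite{Xu} on $\R\times\T$, and Chen \cite{Ch1} on $\R\times\R$, followed it for the anisotropic equation $(i\partial_t+\partial_x^2-|D_y|)u=|u|^2u$. They obtained particular solutions that inherit the growth of \eqref{Sz} in the variable $y$.

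For the isotropic equation \eqref{HW}, both parts of the following problem were, to our knowledge, open.

\begin{problem}\label{Pb}
(a) Are small, smooth and localized solutions of \eqref{HW} global, and how do they behave for large times? (b) Can their Sobolev norms be unbounded, and is this typical?
\end{problem}

\subsubsection*{Motivation and results}
Our starting point is the work of Deng and Pusateri \cite{DP} on quasilinear waves with the weak null condition in $3+1$ dimensions. They restrict the Fourier transform of the profile to rays and show, by oscillation in the angular variables, that only parallel frequencies interact at leading order. This gives a one-dimensional equation in the time $\log t$, with the direction as a parameter. The error is controlled by rotation vector fields and a single scaling vector field.

We apply this reduction to \eqref{HW} and find that the one-dimensional equation is exactly \eqref{Sz} on the line. In \cite{DP} global existence is known beforehand. Here it is deduced from the asymptotic system, whose Lax pair supplies the missing uniform bound. We prove that small localized solutions are global and that
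\begin{equation}\label{informal}
u(t,x)\approx |x|^{-1/2}\,W\big(\log t,\ |x|-t,\ x/|x|\big),
\end{equation}
where $W$ solves \eqref{Sz} for each direction. We also construct $u$ from $W$. Finally, we show that for a dense set of small data a fixed amount of energy sits at frequencies $|\xi|\gtrsim(\log t)^2$ for all large $t$, and that generic small solutions are unbounded in $H^\sigma$ for every $\sigma>1/2$. This settles Problem \ref{Pb} for both signs of $\mu$.

\subsubsection*{Organization of the paper}
Section \ref{secsetup} introduces the profiles and norms, states the theorems, and outlines the proofs. Section \ref{secpre} contains linear estimates and a priori bounds for the two flows. The three theorems are proved in Sections \ref{secglobal}, \ref{secasy} and \ref{seccas}.

\section{Set up and statements}\label{secsetup}

\subsection{The radial profile}
We use the unitary Fourier transform $\wh f(\xi)=(2\pi)^{-d/2}\int e^{-ix\cdot\xi}f(x)\,dx$. A solution of \eqref{HW} on an interval $I$ always belongs to $C(I;H^{10})$. Its profile $f$ is defined by, and satisfies,
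\begin{equation}\label{profile}
f(t):=e^{it|D|}u(t),\qquad i\partial_tf=\mu\,e^{it|D|}(|u|^2u).
\end{equation}
Let $L^2_+\subset L^2(\R)$ be the space of functions with Fourier support in $[0,\infty)$, and let $\Pi$ be the orthogonal projection onto it. For $\theta\in\T=\R/2\pi\Z$ put $\omega_\theta=(\cos\theta,\sin\theta)$. Adapting \cite{DP}, we associate with $f\in L^2(\R^2)$ its \emph{radial profile} $F=\mathcal Rf$. It is the function of $(q,\theta)\in\R\times\T$ whose Fourier transform in $q$ is
\begin{equation}\label{radial}
\wh F(\rho,\theta):=e^{-i\pi/4}\,\mathbf 1_{\rho>0}\,\rho^{1/2}\wh f(\rho\omega_\theta).
\end{equation}
The map $\mathcal R$ is unitary from $L^2(\R^2)$ onto $L^2(\T;L^2_+)$. It transforms the operators
\[
|D|,\qquad \Omega:=x_1\partial_2-x_2\partial_1,\qquad \Lambda:=x\cdot\nabla+1
\]
into $D_q=-i\partial_q$, $\partial_\theta$ and $q\partial_q+\frac12$. For a solution $u$ we write $F(t)=\mathcal Rf(t)$, and similarly for solutions carrying an index or a prime.

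\subsection{Notation}
We write $A\lesssim B$ if $A\le CB$. The constant may depend on the regularity index $m$ when one is present. Inner products are linear in the first entry, and $\la q\ra=(1+q^2)^{1/2}$. Fix a smooth even $\varphi:\R\to[0,1]$ equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $k\in\Z$ let $P_k=\varphi(2^{-k}D_q)-\varphi(2^{1-k}D_q)$ and $k^+=\max(k,0)$. We set $T_n=e^n$.

For $w\in L^2_+\cap L^\infty$ the Hankel operator $H_wh:=\Pi(w\bar h)$ is bounded and antilinear on $L^2_+$. It satisfies $\la H_wh_1,h_2\ra=\la H_wh_2,h_1\ra$, so $H_w^2$ is linear and nonnegative. We put $|H_w|=(H_w^2)^{1/2}$. In Fourier variables $H_w$ is complex conjugation followed by the integral operator on $(0,\infty)$ with kernel $(2\pi)^{-1/2}\wh w(\rho+\rho')$. Computing the Hilbert--Schmidt norm gives
\begin{equation}\label{HS}
\|H_w\|^2\le\frac1{2\pi}\int_0^\infty\rho\,|\wh w(\rho)|^2\,d\rho .
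\end{equation}
We use Peller's theorem on trace class Hankel operators, in its version for the line \cite[Chapter 6]{Pe}:
\begin{equation}\label{Peller}
\Tr|H_w|\approx\sum_{k\in\Z}2^k\|P_kw\|_{L^1}.
\end{equation}

\subsection{Norms and acceptable errors}
The operator $\Lambda$ is skew-adjoint, and we let $\la\Lambda\ra=(1-\Lambda^2)^{1/2}$. For an integer $m\ge10$, let $X^m$ be the Banach space with norm
\begin{equation}\label{Xm}
\|f\|_{X^m}:=\|f\|_{H^m}+\|\Omega^mf\|_{L^2}+\|\la\Lambda\ra^{1-1/m}f\|_{L^2}.
\end{equation}
It contains every $f\in H^m$ with $\Omega^mf,\ x\cdot\nabla f\in L^2$, and in particular every Schwartz function. We also write $X^m$ for the image of this space under $\mathcal R$, with $\|F\|_{X^m}=\|f\|_{X^m}$. The sum of the first two terms in \eqref{Xm} is equivalent to $\|F\|_{H^m(\R\times\T)}$. The norm which will stay bounded in time is
\begin{equation}\label{Znorm}
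\|F\|_Z:=\sup_{\theta\in\T}\Tr|H_{F(\cdot,\theta)}| .
\end{equation}

We record two consequences of the spectral theorem. First,
\begin{equation}\label{interp}
\|f\|_{X^m}\lesssim\|f\|_{L^2}^{1/m^2}\,\|f\|_{X^{m+1}}^{1-1/m^2}.
\end{equation}
Second, let $\mathcal D_hf(x):=e^{-h/2}f(e^{-h}x)$, so that $\mathcal D_h=e^{h/2}e^{-h\Lambda}$. Then for $0<a<1$
\begin{equation}\label{diffchar}
\|\la\Lambda\ra^af\|_{L^2}^2\approx_a\|f\|_{L^2}^2+\int_0^1\|\mathcal D_hf-f\|_{L^2}^2\,\frac{dh}{h^{1+2a}} .
\end{equation}
On radial profiles $\mathcal D_h$ acts by $F(q,\theta)\mapsto F(e^{-h}q,\theta)$.

\begin{definition}[Acceptable error]\label{deferr}
For a solution of size $\e$, we call $\mathcal E(t)\in L^2(\T;L^2_+)$, $t\geq1$, an acceptable error if $|\la\mathcal E(t),G\ra|\lesssim\e^3\,t^{-6/5}\,\|G\|_{X^{10}}$ for all $G\in X^{10}$.
\end{definition}

\subsection{Statements of the main results}
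The first theorem gives global existence and identifies the asymptotic system.

\begin{theorem}[Global solutions and the asymptotic system]\label{Th1}
There is $\e_0>0$ such that, if $\e:=\|u_0\|_{X^{10}}\le\e_0$, the solution of \eqref{HW} exists for all $t\in\R$ and
\begin{equation}\label{decay}
\|u(t)\|_{L^\infty}\lesssim\e\,(1+|t|)^{-1/2}.
\end{equation}
If $u_0\in X^m$ with $m\ge10$, then
\begin{equation}\label{slow}
\|f(t)\|_{X^m}\lesssim(1+|t|)^{C_m\e^2}\|u_0\|_{X^m}.
\end{equation}
For $t\ge1$ the radial profile satisfies, with an acceptable error $\mathcal E$,
\begin{equation}\label{asysys}
i\partial_tF=\frac\mu t\,\Pi(|F|^2F)+\mathcal E .
\end{equation}
\end{theorem}

Let $\Sigma(s)$ denote the flow of \eqref{Sz} in the variable $q$, with $\theta$ as a parameter. It is globally defined on $X^m$ by Lemma \ref{LemSz}.

\begin{theorem}[Modified scattering and wave operators]\label{Th2}
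Let $m\ge10$ and $\gamma=\gamma_m:=1/(20m^2)$. There is $\e_m\in(0,\e_0]$ with the following properties.

(i) If $B:=\|u_0\|_{X^{m+1}}<\infty$ and $\|u_0\|_{X^{10}}\le\e_m$, there is a unique $W_0\in X^m$ such that $W(s)=\Sigma(s)W_0$ satisfies
\begin{equation}\label{scat}
\|F(t)-W(\log t)\|_{X^m}\lesssim B\,t^{-\gamma},\qquad t\ge1 .
\end{equation}
Moreover $\|W_0\|_{X^m}\lesssim B$, $\|W_0\|_Z\lesssim\|u_0\|_{X^{10}}$, and, uniformly in $r$ and $\theta$,
\begin{equation}\label{pointwise}
u(t,r\omega_\theta)=\mathbf 1_{r\ge t/2}\;r^{-1/2}\,W(\log t,r-t,\theta)+O\big(B\,t^{-1/2-\gamma}\big).
\end{equation}

(ii) If $B:=\|W_0\|_{X^{m+1}}\le\e_m$, there is a unique solution of \eqref{HW} on $[0,\infty)$ satisfying \eqref{scat}. It obeys $\|u(0)\|_{X^m}\lesssim B$.
\end{theorem}

\begin{theorem}[Energy cascade]\label{Th3}
Let $m\ge10$. There is $\e_*=\e_*(m)\in(0,\e_0]$ such that the following holds in the open subset $\mathcal O:=\{u_0\in X^m:\|u_0\|_{X^{10}}<\e_*\}$ of $X^m$.

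(i) For $u_0$ in a dense subset of $\mathcal O$ there is $c>0$ such that
\begin{equation}\label{cascade}
\int_{|\xi|\ge c(\log t)^2}|\xi|\,|\wh u(t,\xi)|^2\,d\xi\ge c\qquad\text{for all large }t .
\end{equation}
In particular $\liminf_{t\to\infty}(\log t)^{1-2\sigma}\|u(t)\|_{H^\sigma}>0$ for $1/2<\sigma\le m$.

(ii) For $u_0$ in a dense $G_\delta$ subset of $\mathcal O$,
\begin{equation}\label{generic}
\limsup_{t\to\infty}\frac{\|u(t)\|_{H^\sigma}}{(\log t)^\beta}=\infty\qquad\text{whenever}\quad\tfrac12<\sigma\le m,\quad\beta<2\sigma-1 .
\end{equation}
\end{theorem}

Some remarks on these statements follow.

\begin{itemize}
\item[-] The condition $\sigma>1/2$ is optimal. By \eqref{decay} and the conservation laws, the $H^{1/2}$ norm is bounded.

\item[-] No nonzero solution in Theorem \ref{Th2}(i) scatters linearly. If $f(t)$ converges in $L^2$, then $W(s)$ has an $L^2$ limit $W_\infty$. Since $W$ is bounded in $L^\infty$, \eqref{Sz} forces $\Pi(|W_\infty|^2W_\infty)=0$. Pairing with $W_\infty$ gives $W_\infty=0$, and then $u_0=0$ by conservation of the $L^2$ norm.

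\item[-] Theorem \ref{Th2} reduces finer questions on $u$ to the Szeg\H{o} flow on the line. For that flow a resolution into solitons and breathers was recently obtained in \cite{GG4}.

\item[-] We do not treat large data, and we do not close the gap between \eqref{generic} and \eqref{slow}. The numerical exponents are chosen for ease of verification.
\end{itemize}

\subsection{Ideas and structure of the proof}
There are four steps.

\smallskip
{\it Step 1: Parallel interactions.} Stationary phase on the circle of directions approximates a free wave by $r^{-1/2}F(r-t,\theta)$. Inserting this in the nonlinearity leaves only collinear frequencies, as in \cite{DP}. The negative frequencies of $|F|^2F$ generate an incoming wave, which is not small in $L^2$. Its profile lies near $q=-2t$, however, so it is small when tested against a localized function. For this reason Definition \ref{deferr} uses a dual norm, in the spirit of the testing method of Ifrim and Tataru \cite{IT}. No normal form is needed.

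\smallskip
{\it Step 2: The uniform bound.} The Lax pair shows that $\Sigma$ conserves the $Z$ norm, and by \eqref{Peller} this norm controls $L^\infty$. This observation is due to G\'erard and Grellier \cite{GG1}, and it was used for modified scattering in \cite{Xu,Ch1}. On each interval $[T,eT]$ we compare $F$ with an exact Szeg\H{o} solution in $L^2$, for which the dual bound suffices. By interpolation, $\|F\|_Z$ then changes by a summable amount.

\smallskip
{\it Step 3: Passing between the two flows.} Both flows are Lipschitz in $L^2$, with constants of size $t^{C\e^2}$. Summing the comparisons of Step 2 produces $W$ from $u$, and $u$ from $W$, with a small loss of regularity. The fractional exponent in \eqref{Xm} leaves room for this loss.

\smallskip
{\it Step 4: The cascade.} For rational solutions of \eqref{Sz}, growth is caused by a multiple singular value of the Hankel operator \cite{Po2,GP1}. This is a degenerate condition, and we need it on a set of directions of positive measure. We give an explicit small perturbation, independent of $\theta$, which creates it in every direction at once. Step 3 carries this dense family back to initial data. Genericity then follows from Baire's theorem, as in \cite{Ha,GG3,GP1}.

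\section{Linear estimates and a priori bounds}\label{secpre}

\subsection{Bounds on radial profiles}

\begin{lemma}\label{LemEmb}
For $F\in X^{10}$ we have
\begin{gather}
\la q\ra^{1/2}|F(q,\theta)|+|q|^{3/4}\big||D_q|^{1/2}F(q,\theta)\big|\lesssim\|F\|_{X^{10}},\label{emb1}\\
\|F\|_{L^\infty}\lesssim\|F\|_Z\lesssim\|F\|_{L^2}^{1/100}\,\|F\|_{X^{10}}^{99/100}.\label{emb2}
\end{gather}
\end{lemma}

\begin{proof}
Normalize $\|F\|_{X^{10}}=1$, and let $\alpha=\|F\|_{L^2}\le1$ and $F_k=P_kF$. For any $G$, Plancherel's theorem gives $\|\la2^kq\ra P_kG\|_{L^2}\lesssim\|\wh G\|_{L^2}+\|\rho\partial_\rho\wh G\|_{L^2}$, uniformly in $k$. Interpolating with the $L^2$ boundedness of $P_k$, we get $\|\la2^kq\ra^{9/10}F_k\|_{L^2}\lesssim1$. For $j\ge0$ let $\chi_{jk}$ be the indicator function of $\{2^j\le\la2^kq\ra<2^{j+1}\}$. Then
\[
\|\chi_{jk}F_k\|_{L^2}\lesssim\min\big(\alpha,\,2^{-0.9j},\,2^{-10k^+}\big)\le\alpha^{0.02}\,2^{-0.8j}\,2^{-0.9k^+},
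\]
where we took a geometric mean with weights $0.02$, $0.89$, $0.09$. Now apply the inequality $\|g\|_{L^\infty(\T)}\lesssim\|g\|_{L^2(\T)}^{0.95}\|g\|_{H^{10}(\T)}^{0.05}$ to the $L^2_q$-valued function $g=\chi_{jk}F_k$. Since $0.8\cdot0.95>3/4$, we can sum in $j$ and obtain
\begin{equation}\label{emb3}
\sup_\theta\big\|\la2^kq\ra^{3/4}F_k(\cdot,\theta)\big\|_{L^2_q}\lesssim\alpha^{1/100}\,2^{-3k^+/4}.
\end{equation}
By Cauchy--Schwarz, $2^k\|F_k(\cdot,\theta)\|_{L^1}\lesssim\alpha^{1/100}2^{k/2-3k^+/4}$, which is summable in $k$. Together with \eqref{Peller} and Bernstein's inequality $\|P_kw\|_{L^\infty}\lesssim2^k\|P_kw\|_{L^1}$, this proves \eqref{emb2}.

Both $F_k$ and $2^{-k/2}|D_q|^{1/2}F_k$ are convolutions of $F_k$ with kernels $2^k\psi(2^kq)$, where $\psi$ is a fixed Schwartz function. Hence \eqref{emb3} gives
\[
|F_k|+2^{-k/2}\big||D_q|^{1/2}F_k\big|\lesssim2^{k/2-3k^+/4}\la2^kq\ra^{-3/4}.
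\]
Summing in $k$ yields \eqref{emb1}.
\end{proof}

\subsection{Angular stationary phase}
For $t\ge1$ define
\[
(A_tF)(r\omega_\theta):=\mathbf 1_{r\ge t/2}\;r^{-1/2}F(r-t,\theta).
\]
In polar coordinates one sees that $\|A_tF\|_{L^2(\R^2)}\le\|F\|_{L^2}$.

\begin{lemma}\label{LemLin}
For $f\in X^{10}$, $F=\mathcal Rf$ and $t\ge1$,
\begin{equation}\label{lin1}
\|e^{-it|D|}f-A_tF\|_{L^\infty}\lesssim t^{-3/4}\|F\|_{X^{10}}.
\end{equation}
Consequently
\begin{equation}\label{lin2}
\|e^{-it|D|}f\|_{L^\infty}+\|A_tF\|_{L^\infty}\lesssim t^{-1/2}\|F\|_Z+t^{-3/4}\|F\|_{X^{10}}\lesssim t^{-1/2}\|F\|_{X^{10}}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{radial}, for $x=r\omega_\theta$,
\begin{align}
e^{-it|D|}f(x)&=\frac{e^{i\pi/4}}{2\pi}\int_0^\infty e^{-it\rho}\rho^{1/2}\int_\T e^{ir\rho\cos\phi}\,\wh F(\rho,\theta+\phi)\,d\phi\,d\rho\label{lin3}\\
&=\frac{e^{i\pi/4}}{\sqrt{2\pi}}\int_\T\big(|D_q|^{1/2}F\big)(x\cdot\omega_\phi-t,\phi)\,d\phi .\label{lin4}
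\end{align}
If $r<t/2$, then $|x\cdot\omega_\phi-t|\ge t/2$, and \eqref{lin1} follows from \eqref{lin4} and \eqref{emb1}.

Let $r\ge t/2$. For every $\lambda>0$ we have
\[
\int_\T e^{i\lambda\cos\phi}g(\phi)\,d\phi=\sqrt{\frac{2\pi}\lambda}\Big(e^{i(\lambda-\pi/4)}g(0)+e^{-i(\lambda-\pi/4)}g(\pi)\Big)+O\big(\lambda^{-3/4}\|g\|_{H^3(\T)}\big).
\]
For $\lambda\le1$ each term is bounded by the error. For $\lambda\ge1$ this follows from the stationary phase formula, whose error is $O(\lambda^{-1}\|g\|_{C^2})$; see \cite[Theorem 7.7.5]{Ho}. Inserting it in \eqref{lin3} gives
\begin{multline*}
e^{-it|D|}f(x)=r^{-1/2}F(r-t,\theta)+ir^{-1/2}F(-r-t,\theta+\pi)\\
+O\Big(r^{-3/4}\int_0^\infty\rho^{-1/4}\|\wh F(\rho,\cdot)\|_{H^3(\T)}\,d\rho\Big).
\end{multline*}
The second term is $O(t^{-1}\|F\|_{X^{10}})$ by \eqref{emb1}. Since $\rho^{-1/4}\la\rho\ra^{-1}\in L^2(0,\infty)$, the last integral is $O(\|F\|_{H^4(\R\times\T)})$. This proves \eqref{lin1}, and \eqref{lin2} then follows from \eqref{emb2}.
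\end{proof}

\subsection{Energy bounds}
Let $Y^m$ be the space normed by $\|u\|_{H^m}+\|\Omega^mu\|_{L^2}$. The Moser product inequality, applied on $\R^2$ and on each circle $|x|=r$, gives
\begin{equation}\label{tame}
\|uv\|_{Y^m}\lesssim\|u\|_{L^\infty}\|v\|_{Y^m}+\|u\|_{Y^m}\|v\|_{L^\infty}.
\end{equation}
The group $e^{it|D|}$ is isometric on $H^m$ and on $Y^m$. Thus \eqref{HW} is locally well posed in these spaces, with continuous dependence on the data. A solution extends, and keeps its regularity, as long as its $L^\infty$ norm remains bounded.

\begin{lemma}\label{LemEn}
Let $0\le t_0\le t_1$, $L=(1+t_1)/(1+t_0)$ and $\kappa\le1$. Let $u,u'$ be solutions on $[t_0,t_1]$ whose $L^\infty$ norms at time $t$ are at most $\kappa(1+t)^{-1/2}$. Then for $i\in\{0,1\}$ and $m\ge10$,
\begin{align}
\|f(t_i)-f'(t_i)\|_{L^2}&\le L^{3\kappa^2}\|f(t_{1-i})-f'(t_{1-i})\|_{L^2},\label{Lip}\\
\|f(t_i)\|_{X^m}&\le C_mL^{C_m\kappa^2}\|f(t_{1-i})\|_{X^m}.\label{En}
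\end{align}
\end{lemma}

\begin{proof}
Gronwall's inequality, applied to \eqref{profile}, gives \eqref{Lip}. With \eqref{tame} it also gives the $Y^m$ part of \eqref{En}.

It remains to estimate $d_h(t):=\|\mathcal D_hf(t)-f(t)\|_{L^2}$ for $0<h\le1$. Let $\alpha$ be the conserved $L^2$ norm of $u$. If $t,t'\in[t_0,t_1]$ and $t\le t'\le e^ht$, then \eqref{profile} gives
\begin{equation}\label{short}
\|f(t')-f(t)\|_{L^2}\le\alpha\int_t^{t'}\frac{d\tau}{1+\tau}\le\alpha h .
\end{equation}
We claim that
\begin{equation}\label{dh}
d_h(t_i)\le L^{3\kappa^2}\big(d_h(t_{1-i})+C\alpha h\big).
\end{equation}
If $t_1\le e^ht_0$ this follows from \eqref{short}. Otherwise consider the rescaled solution $u^h(t)=\mathcal D_hu(e^{-h}t)$ on $[e^ht_0,t_1]$. It satisfies the same $L^\infty$ bound as $u$, and its profile is $f^h(t)=\mathcal D_hf(e^{-h}t)$. By \eqref{short}, $\|f^h(t)-f(t)\|_{L^2}$ equals $d_h(t_0)+O(\alpha h)$ at $t=e^ht_0$, and $d_h(t_1)+O(\alpha h)$ at $t=t_1$. So \eqref{dh} follows from \eqref{Lip} applied to $u^h$ and $u$. We conclude by squaring \eqref{dh} and using \eqref{diffchar}.
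\end{proof}

\subsection{Bounds for the Szeg\H{o} flow}
The next lemma is the Lax pair of \cite{GG1,Po1}. We include the proof to fix the signs.

\begin{lemma}\label{LemLax}
Let $w\in C(I;H^1\cap L^2_+)$ solve \eqref{Sz}, with $0\in I$. Put $H_s=H_{w(s)}$ and $\mathsf T_sh=\Pi(|w(s)|^2h)$. Let $U(s)$ be the unitary operators on $L^2_+$ defined by $i\partial_sU=\mu\mathsf T_sU$, $U(0)=\mathrm{Id}$. Then
\begin{equation}\label{Lax}
w(s)=U(s)w(0),\qquad H_sU(s)=U(s)\,e^{i\mu sH_0^2}H_0,\qquad H_s^2=U(s)H_0^2U(s)^*.
\end{equation}
\end{lemma}

\begin{proof}
The first identity holds because \eqref{Sz} reads $i\partial_sw=\mu\mathsf T_sw$. We drop the index $s$. From $(1-\Pi)g=\overline{\Pi\bar g}$ we get, for $h\in L^2_+$,
\[
\Pi(|w|^2w\bar h)=\mathsf THh+H\big(w\,\Pi(\bar wh)\big),\qquad w\,\Pi(\bar wh)=\mathsf Th-H^2h .
\]
Hence $\partial_sH=-i\mu(\mathsf TH+H\mathsf T-H^3)$. Since $H$ is antilinear, $\widetilde H:=U^*HU$ satisfies $\partial_s\widetilde H=i\mu\widetilde H^3$, and therefore $\partial_s(\widetilde H^2)=0$. Thus $\widetilde H^2=H_0^2$ and $\widetilde H=e^{i\mu sH_0^2}H_0$.
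\end{proof}

\begin{lemma}\label{LemSz}
For $m\ge10$, equation \eqref{Sz} defines a global flow $\Sigma(s)$ on $X^m$ which conserves the $Z$ norm. If $\|G\|_Z,\|G'\|_Z\le\kappa$, then for all $s\in\R$
\begin{equation}\label{Szb}
\|\Sigma(s)G-\Sigma(s)G'\|_{L^2}\le e^{C\kappa^2|s|}\|G-G'\|_{L^2},\qquad
\|\Sigma(s)G\|_{X^m}\le C_me^{C_m\kappa^2|s|}\|G\|_{X^m}.
\end{equation}
\end{lemma}

\begin{proof}
Equation \eqref{Sz} is an ordinary differential equation in the algebra $H^m(\R\times\T)$, so it has a local solution. Lemma \ref{LemLax} applies for each $\theta$ and shows that the $Z$ norm is conserved. By \eqref{emb2} this norm is finite, and the solution is bounded in $L^\infty$ by $C\kappa$. The Moser and Gronwall inequalities now give global existence, the $H^m(\R\times\T)$ bound, and the first estimate in \eqref{Szb}. The dilation $q\mapsto e^{-h}q$ commutes with the flow and preserves the $Z$ norm. Applying the first estimate with $G'=\mathcal D_hG$ and using \eqref{diffchar} completes the proof.
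\end{proof}

\section{Proof of Theorem \ref{Th1}: The Asymptotic System}\label{secglobal}

\subsection{The approximation lemmas}
The theorem rests on two lemmas. The first reduces the nonlinearity to parallel interactions.

\begin{lemma}[Parallel interactions]\label{LemPar}
Let $f,g\in X^{10}$, $F=\mathcal Rf$, $G=\mathcal Rg$, $t\ge1$ and $v=e^{-it|D|}f$. Then
\[
\Big|\big\la e^{it|D|}(|v|^2v),g\big\ra-\frac1t\big\la\Pi(|F|^2F),G\big\ra\Big|\lesssim t^{-5/4}\,\|F\|_{X^{10}}^3\|G\|_{X^{10}} .
\]
\end{lemma}

The second compares the two flows over one unit of logarithmic time.

\begin{lemma}[One step comparison]\label{LemStep}
There are absolute constants $\kappa_0\in(0,1]$ and $C_0\ge1$ with the following property. Let $T\ge1$, $t_0\in J:=[T,eT]$ and $0<\kappa\le\kappa_0$. Assume that
\[
\|G\|_Z\le\kappa,\qquad M:=\|G\|_{X^{10}}\le\kappa\,T^{1/1000}.
\]
Then the solution of \eqref{HW} with $F(t_0)=G$ exists on $J$. With $V(t):=\Sigma(\log(t/t_0))G$ we have, for $t\in J$,
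\begin{align}
\|u(t)\|_{L^\infty}&\le C_0\,\kappa\,(1+t)^{-1/2},\label{st1}\\
\|F(t)-V(t)\|_{L^2}&\le C_0\,M\,T^{-1/9},\label{st2}\\
\|F(t)-V(t)\|_Z&\le C_0\,\kappa^{101/100}\,T^{-1/5000}.\label{st3}
\end{align}
\end{lemma}

\subsection{Proof of Lemma \ref{LemPar}}
The first pairing equals $\int v\,\bar v\,v\,\overline{e^{-it|D|}g}\,dx$. Replace the four free waves by $A_tF$ or $A_tG$, one at a time. In each difference, estimate the replaced factor by \eqref{lin1}, a second factor by \eqref{lin2}, and the remaining two in $L^2$. The total error is $O(t^{-5/4}\|F\|_{X^{10}}^3\|G\|_{X^{10}})$. With $q=r-t$,
\[
\int_{\R^2}|A_tF|^2A_tF\,\overline{A_tG}\,dx=\int_\T\int_\R\frac{\mathbf 1_{q\ge-t/2}}{t+q}\,|F|^2F\,\overline G\,dq\,d\theta .
\]
For every $q\in\R$ the weight differs from $1/t$ by at most $2|q|t^{-2}$. By \eqref{emb1}, $|q||F|^2\lesssim\|F\|_{X^{10}}^2$. Replacing the weight by $1/t$ therefore costs $O(t^{-2}\|F\|_{X^{10}}^3\|G\|_{L^2})$. Since $\Pi G=G$, the lemma follows. \qed

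\subsection{Proof of Lemma \ref{LemStep}}
By \eqref{emb2} and \eqref{lin2}, the quantity
\[
\mathcal N(t):=(1+t)^{1/2}\|u(t)\|_{L^\infty}+\|F(t)\|_{L^\infty}
\]
is $O(\kappa)$ at $t=t_0$. It is continuous in $t$, because $u$ is continuous in $Y^{10}$. Consider an interval $J'\subset J$, containing $t_0$, on which $u$ exists and $\mathcal N\le1$. Lemmas \ref{LemEn} and \ref{LemSz} give, on $J'$,
\[
\|F(t)\|_{X^{10}}+\|V(t)\|_{X^{10}}\lesssim M,\qquad\|V(t)\|_{L^\infty}\lesssim\|V(t)\|_Z\le\kappa .
\]
We have $i\partial_tV=\mu t^{-1}\Pi(|V|^2V)$. Using \eqref{profile}, and Lemma \ref{LemPar} with the test function $F(t)-V(t)$, we obtain
\[
\Big|\frac d{dt}\|F-V\|_{L^2}^2\Big|\lesssim t^{-1}\|F-V\|_{L^2}^2+t^{-5/4}M^4 .
\]
As $F(t_0)=V(t_0)$, it follows that $\|F-V\|_{L^2}\lesssim M^2T^{-1/8}$ on $J'$. This implies \eqref{st2}. By \eqref{emb2},
\[
\|F-V\|_Z\lesssim M^{101/100}\,T^{-1/800}\le\kappa^{101/100}\,T^{-1/5000},
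\]
which is \eqref{st3}. In particular $\|F\|_Z\lesssim\kappa$. Then \eqref{emb2} and \eqref{lin2} give $\mathcal N\lesssim\kappa+T^{-1/4}M\lesssim\kappa$ on $J'$, which contains \eqref{st1}. For small $\kappa_0$ this improves the assumption $\mathcal N\le1$. By continuity and the extension criterion, we may take $J'=J$. \qed

\subsection{Conclusion of the proof}
Since $\bar u(-t)$ also solves \eqref{HW}, it suffices to consider $t\ge0$. Let $\kappa=K\e$, where $K$ is a large absolute constant and $\e_0$ is small in terms of $K$. We show by induction on $n\ge0$ that $u$ exists on $[0,T_n]$, satisfies \eqref{st1} there, and that
\begin{equation}\label{ind}
\|F(T_n)\|_Z\le\frac\kappa2+C_0\,\kappa^{101/100}\sum_{0\le l<n}T_l^{-1/5000}.
\end{equation}
For small $\e_0$ the right side is at most $\kappa$ for every $n$.

The case $n=0$ follows from the local theory, \eqref{En} and \eqref{emb2}, if $K$ is large. Assume the claim for $n$. Then \eqref{En} gives
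\[
\|F(T_n)\|_{X^{10}}\le C\e\,(1+T_n)^{C(C_0\kappa)^2}\le\kappa\,T_n^{1/1000},
\]
because $C$ does not depend on $K$. So Lemma \ref{LemStep} applies with $t_0=T=T_n$. It extends $u$ and \eqref{st1} to $[0,T_{n+1}]$. Since $\Sigma$ conserves the $Z$ norm, \eqref{st3} gives \eqref{ind} for $n+1$.

This proves global existence and \eqref{decay}. The bound \eqref{slow} is then \eqref{En}. Finally, \eqref{asysys} follows from \eqref{profile}, Lemma \ref{LemPar} and \eqref{slow}. \qed

\section{Proof of Theorem \ref{Th2}: Nonlinear Asymptotics}\label{secasy}

Fix $m\ge10$ and let $\delta=\gamma/2\le1/4000$. In this section $\kappa$ is small enough, in terms of $m$, that all exponents $C\kappa^2$ arising from Lemmas \ref{LemEn} and \ref{LemSz} at regularity up to $m+1$ are at most $\delta$. By \eqref{interp}, for $T\geq1$,
\begin{equation}\label{upgrade}
\|G\|_{L^2}\lesssim BT^{2\delta-1/9}\quad\text{and}\quad\|G\|_{X^{m+1}}\lesssim BT^{2\delta}\quad\Longrightarrow\quad\|G\|_{X^m}\lesssim BT^{-\gamma},
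\end{equation}
since $2\delta-1/(9m^2)\le-\gamma$.

\subsection{Construction of the asymptotic profile}
Let $u_0$ be as in part (i), and let $\kappa=K\|u_0\|_{X^{10}}$ as in Section \ref{secglobal}. Define $W^n(s):=\Sigma(s-n)F(T_n)$. By \eqref{ind}, \eqref{slow} and Lemma \ref{LemSz},
\[
\|W^n(s)\|_Z\le\kappa,\qquad\|W^n(s)\|_{X^{m+1}}\lesssim BT_n^{2\delta}\qquad(0\le s\le n+1).
\]
By \eqref{st2},
\begin{equation}\label{FWn}
\|F(t)-W^n(\log t)\|_{L^2}\lesssim BT_n^{\delta-1/9},\qquad t\in[T_n,T_{n+1}].
\end{equation}
At $t=T_{n+1}$ this bounds $W^{n+1}(n+1)-W^n(n+1)$. Flowing backward with \eqref{Szb} and applying \eqref{upgrade}, we find
\[
\|W^{n+1}(s)-W^n(s)\|_{X^m}\lesssim BT_n^{-\gamma},\qquad0\le s\le n+1 .
\]
Thus $W^n$ converges in $X^m$, locally uniformly in $s\ge0$, to a solution $W(s)=\Sigma(s)W_0$ with $\|W_0\|_{X^m}\lesssim B$ and $\|W_0\|_Z\le\kappa$. Applying \eqref{upgrade} to \eqref{FWn}, and adding the tail of the series, gives \eqref{scat}. Formula \eqref{pointwise} follows from \eqref{lin1}, \eqref{slow}, \eqref{scat} and \eqref{lin2}.

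If $W'$ also satisfies \eqref{scat}, then $\|W(s)-W'(s)\|_{X^m}=O(e^{-\gamma s})$. The $Z$ norm is conserved, so $\|W'(0)\|_Z=\|W_0\|_Z\le\kappa$. Now \eqref{Szb} gives $\|W_0-W'(0)\|_{L^2}=O(e^{(\delta-\gamma)s})$ for every $s$, and hence $W'=W$. This proves part (i).

\subsection{Construction of the wave operator}
We prove a statement in which only the $Z$ norm is small. This form is needed in Section \ref{seccas}.

\begin{proposition}\label{PropWO}
For $m\ge10$ there are $\kappa_m>0$ and $K_m\ge1$ with the following property. Let $0<\kappa\le\kappa_m$, let $n_0\ge0$ be an integer, and assume that
\[
\|W_0\|_Z\le\kappa,\qquad\|W_0\|_{X^{m+1}}\le B,\qquad K_mB\le\kappa\,T_{n_0}^{\gamma}.
\]
Then there is a solution of \eqref{HW} on $[T_{n_0},\infty)$ which satisfies $\|u(t)\|_{L^\infty}\le2C_0\kappa(1+t)^{-1/2}$ and \eqref{scat} on that interval.
\end{proposition}

\begin{proof}
For $n\ge n_0$ let $u_n$ be the solution of \eqref{HW} with $F_n(T_n)=W(n)$. If $K_m$ is large, \eqref{Szb} gives
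\[
\|W(s)\|_{X^{10}}+\|W(s)\|_{X^{m+1}}\le CBT_n^\delta\le\kappa\,T_n^{1/1000},\qquad n\le s\le n+1 .
\]
By Lemma \ref{LemStep} with $t_0=T_{n+1}$, the solution $u_{n+1}$ exists on $[T_n,T_{n+1}]$, satisfies \eqref{st1} there, and
\begin{equation}\label{WO1}
\|F_{n+1}(t)-W(\log t)\|_{L^2}\lesssim BT_n^{\delta-1/9},\qquad t\in[T_n,T_{n+1}].
\end{equation}

We claim that $u_n$ exists on $[T_{n_0},T_n]$ and satisfies there
\begin{equation}\label{WO2}
(1+t)^{1/2}\|u_n(t)\|_{L^\infty}\le C_0\kappa+C_1B\sum_{n_0\le l<n}T_l^{-\gamma},
\end{equation}
where $C_1=C_1(m)$ is determined below, independently of $K_m$. For large $K_m$ the right side is at most $2C_0\kappa$. For $n=n_0$ the claim is \eqref{st1} at $t=t_0=T_{n_0}$.

Assume the claim for $n$. Continue $u_{n+1}$ backward from $T_n$, within $[T_{n_0},T_n]$, as long as $(1+t)^{1/2}\|u_{n+1}(t)\|_{L^\infty}\le3C_0\kappa$. For such $t$, Lemma \ref{LemEn} and \eqref{WO1} at time $T_n$ give
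\[
\|F_n(t)\|_{X^{m+1}}+\|F_{n+1}(t)\|_{X^{m+1}}\lesssim BT_n^{2\delta},\qquad\|F_{n+1}(t)-F_n(t)\|_{L^2}\lesssim BT_n^{2\delta-1/9}.
\]
Hence, by \eqref{upgrade} and \eqref{lin2},
\begin{equation}\label{WO3}
\|F_{n+1}(t)-F_n(t)\|_{X^m}+(1+t)^{1/2}\|u_{n+1}(t)-u_n(t)\|_{L^\infty}\le C_1BT_n^{-\gamma}.
\end{equation}
This gives \eqref{WO2} for $n+1$ at these times. In particular the threshold $3C_0\kappa$ is never reached, so $u_{n+1}$ extends down to $T_{n_0}$. The claim is proved, and \eqref{WO3} holds on $[T_{n_0},T_n]$.

By \eqref{WO3}, $F_n$ converges in $X^m$, locally uniformly in time, to the radial profile of a solution with the stated $L^\infty$ bound. For $t\in[T_n,T_{n+1}]$ we apply \eqref{upgrade} to \eqref{WO1} and add \eqref{WO3} over the indices $n+1,n+2,\dots$. This gives \eqref{scat}.
\end{proof}

To prove part (ii), apply the proposition with $n_0=0$ and with $\kappa$ a large multiple of $B$. Then $\|F(1)\|_{X^m}\lesssim B$. The local theory and \eqref{En} extend $u$ to $[0,1]$, with $\|u(0)\|_{X^m}\lesssim B$.

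If $u'$ is another solution satisfying \eqref{scat}, then $\|u'(t)-u(t)\|_{L^\infty}=O(t^{-1/2-\gamma})$ by \eqref{lin2}. So \eqref{Lip} applies on $[t_0,t]$, with the constant $3C_0\kappa$, once $t_0$ is large. It gives $\|u'(t_0)-u(t_0)\|_{L^2}=O(t^{\delta-\gamma})$ for all $t\ge t_0$, and hence $u'=u$. \qed

\section{Proof of Theorem \ref{Th3}: The Energy Cascade}\label{seccas}

\subsection{A dense family of asymptotic data}
Let $b(q)=(q-i)/(q+i)$. Denote by $\mathcal P$ the set of functions
\begin{equation}\label{classP}
W_0(q,\theta)=\sum_{j=1}^nc_j(\theta)\big(b(q)^j-1\big)+\eta\big(b(q)^{2n+2}-1\big),
\end{equation}
where $n\ge0$, $\eta>0$, and the $c_j$ are trigonometric polynomials.

\begin{lemma}\label{LemDense}
Let $m\ge10$. Schwartz functions on $\R^2$ are dense in $X^m$, and $\mathcal P$ is dense in the corresponding space of radial profiles.
\end{lemma}

\begin{proof}
Fourier series in $\theta$ converge in $X^m$, so it suffices to approximate $e^{il\theta}w(q)$. In terms of the function $y\mapsto e^{y/2}\wh w(e^y)$, the norm is equivalent to that of $H^{1-1/m}(\R)\cap L^2(\la e^y\ra^{2m}dy)$. Truncation and mollification show that $C_c^\infty(\R)$ is dense in this space. We may thus assume $\wh w\in C_c^\infty(0,\infty)$. In view of \eqref{radial}, this proves the first assertion.

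For such $w$, the function $w\circ b^{-1}$ is bounded and holomorphic in the unit disc. Its boundary values are smooth and vanish at $z=1$, because $w$ is a Schwartz function. Hence $w=\sum_{j\ge1}a_j(b^j-1)$ with rapidly decreasing $a_j$. Since $|b^j-1|\le2j\la q\ra^{-1}$ and $|\partial_q^kb^j|\lesssim j^k\la q\ra^{-2}$ for $1\le k\le m$, we have $\|b^j-1\|_{X^m}\lesssim j^m$. So the series converges in $X^m$. Finally, for fixed $n$ the last term in \eqref{classP} tends to zero with $\eta$.
\end{proof}

\subsection{Cascade for the Szeg\H{o} equation}
The next lemma is a variant of the growth results of \cite{Po2,GP1}, and the identity \eqref{moment} in its proof is a form of the computation behind the explicit formulas of \cite{Po2,GP2}. We give a direct argument, which requires no information on the other singular values. The idea is that one eigenfunction of the Hankel operator stays near the origin, while the mass of $w$ leaves every bounded set.

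\begin{lemma}\label{LemGrow}
Let $w$ solve \eqref{Sz} with datum $w_0$ of the form \eqref{classP}, where the $c_j$ are constants. Then there is $c\in(0,1]$, depending on $w_0$, such that
\begin{equation}\label{grow}
\int_{cs^2}^\infty\rho\,|\wh w(s,\rho)|^2\,d\rho\ge\eta^2\qquad\text{for all }s\ge1/c .
\end{equation}
\end{lemma}

\begin{proof}
We use the notation of Lemma \ref{LemLax}. Implicit constants may depend on $w_0$. Put $\zeta(s)=\Pi(|w(s)|^2)=H_sw(s)$ and $\zeta_0=\zeta(0)$. By \eqref{Lax},
\begin{equation}\label{zeta}
\zeta(s)=U(s)\,e^{i\mu sH_0^2}\zeta_0 .
\end{equation}

{\it Step 1: Motion of eigenfunctions.} Let $\mathcal V$ be the space of $g\in L^2_+$ for which
\[
q\,g=\ell(g)+Qg,\qquad\text{with}\quad\ell(g)\in\mathbb C,\quad Qg\in L^2_+ .
\]
It is a Banach space with norm $\|g\|_{L^2}+|\ell(g)|+\|Qg\|_{L^2}$. If $\la q\ra\psi\in L^2$, the Cauchy integral formula for $\Pi$ shows that $\Pi\psi\in\mathcal V$, with
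\begin{equation}\label{Cauchy}
Q\Pi\psi=\Pi(q\psi),\qquad\ell(\Pi\psi)=\frac i{2\pi}\int_\R\psi\,dq .
\end{equation}
Taking $\psi=|w|^2g$ with $g\in\mathcal V$, we get
\begin{equation}\label{comm}
Q\mathsf T_sg=\mathsf T_sQg+\ell(g)\,\zeta(s),\qquad\ell(\mathsf T_sg)=\frac i{2\pi}\la g,\zeta(s)\ra .
\end{equation}
So $\mathsf T_s$ is bounded on $\mathcal V$ and depends continuously on $s$. Therefore $U(\cdot)g_0\in C^1(\R;\mathcal V)$ for $g_0\in\mathcal V$.

On $\rho>0$, $\wh w_0$ is a polynomial times $e^{-\rho}$. Hence the range of $H_0$ lies in the span of $(q+i)^{-j}$, $1\le j\le2n+2$, which is contained in $\mathcal V$. Suppose that $H_0^2g_0=\lambda^2g_0$ with $\lambda>0$. Let $g(s)=U(s)g_0$ and $\nu=\la g_0,\zeta_0\ra/(2\pi\lambda^2)$. Applying \eqref{Cauchy} to $\psi=w_0\overline{H_0g_0}$ gives
\[
\lambda^2\ell(g_0)=\frac i{2\pi}\la w_0,H_0g_0\ra=\frac i{2\pi}\la g_0,\zeta_0\ra,
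\]
that is, $\ell(g_0)=i\nu$. By \eqref{comm} and \eqref{zeta}, $\partial_s\ell(g)=\mu\lambda^2\nu e^{-i\mu\lambda^2s}$ and $\partial_s(U^*Qg)=-i\mu\,\ell(g)\,e^{i\mu sH_0^2}\zeta_0$. Integrating, we obtain
\begin{equation}\label{moment}
\ell(g(s))=i\nu e^{-i\mu\lambda^2s},\qquad U(s)^*Qg(s)=Qg_0+\mu\nu\int_0^se^{i\mu s'(H_0^2-\lambda^2)}\zeta_0\,ds' .
\end{equation}

{\it Step 2: The mass leaves bounded sets.} The function $\zeta_0=H_0w_0$ is orthogonal to $\ker H_0=\ker H_0^2$. It is therefore a finite sum of nonzero eigenfunctions $\zeta_\lambda$ of $H_0^2$, with distinct eigenvalues $\lambda^2>0$. For $g_0=\zeta_\lambda$ we have $\nu>0$. In the integral in \eqref{moment} every component other than $\zeta_\lambda$ oscillates and gives a bounded contribution. Thus
\[
q\,g(s)=i\nu e^{-i\mu\lambda^2s}+\mu\nu s\,g(s)+O_{L^2}(1).
\]
Dividing by $\la q\ra$ and taking $L^2$ norms gives $\|\la q\ra^{-1}U(s)\zeta_\lambda\|_{L^2}\lesssim s^{-1}$ for $s\ge1$. By \eqref{zeta} the same bound holds for $\zeta(s)$. Since $|w|^2=\zeta+\bar\zeta$, we conclude that
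\begin{equation}\label{leave}
\|\la q\ra^{-1/2}w(s)\|_{L^4}\lesssim s^{-1/2},\qquad s\ge1 .
\end{equation}

{\it Step 3: One eigenfunction stays.} Let $\phi_0=b^n(q+i)^{-2}$. For $0\le j\le n$, the function $b^j\bar\phi_0$ is the complex conjugate of $b^{n-j}(q+i)^{-2}\in L^2_+$, so it is annihilated by $\Pi$. Also $b^{2n+2}\bar\phi_0=\phi_0$. Therefore, whatever the coefficients $c_j$,
\[
H_0\phi_0=\eta\,\phi_0 .
\]
Each of the functions $b^j\bar\phi_0$ just considered is rational, is $O(q^{-2})$ at infinity, and has its poles in a single half-plane. Hence each has integral zero. It follows that $\la\phi_0,\zeta_0\ra=\la w_0,H_0\phi_0\ra=\eta\int w_0\bar\phi_0\,dq=0$. So $\nu=0$ for $\phi(s):=U(s)\phi_0$, and \eqref{moment} gives $q\phi(s)=U(s)(q\phi_0)$. Together with \eqref{Lax}, this yields
\begin{equation}\label{stay}
\|\la q\ra\phi(s)\|_{L^2}=\|\la q\ra\phi_0\|_{L^2},\qquad\|H_s\phi(s)\|_{L^2}=\eta\|\phi(s)\|_{L^2}=\eta\|\phi_0\|_{L^2}.
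\end{equation}

{\it Step 4: Conclusion.} Let $s\ge1/c$ and $N=cs^2\ge1$. Split $w(s)=w_{\rm lo}+w_{\rm hi}$, with $w_{\rm lo}=\varphi(D_q/N)w(s)$. The convolution kernel of $\varphi(D_q/N)$, multiplied by $\la q\ra^{1/2}$, has $L^{4/3}$ norm $O(N^{1/4})$. By H\"older's inequality and \eqref{leave},
\[
\|\la q\ra^{-1/2}w_{\rm lo}\|_{L^\infty}\lesssim N^{1/4}s^{-1/2}=c^{1/4}.
\]
For small $c$, the first identity in \eqref{stay} then gives $\|H_{w_{\rm lo}}\phi(s)\|_{L^2}\le\frac\eta2\|\phi_0\|_{L^2}$. The second gives $\|H_{w_{\rm hi}}\|\ge\eta/2$. Since $|\wh w_{\rm hi}|\le\mathbf 1_{\rho\ge N}|\wh w|$, inequality \eqref{HS} shows that the integral in \eqref{grow} is at least $\pi\eta^2/2$.
\end{proof}

\subsection{Proof of part (i)}
We first check that \eqref{cascade} holds for every solution with $\|F(t)-\Sigma(\log t)W_0\|_{X^{10}}\to0$ for some $W_0\in\mathcal P$. Lemma \ref{LemGrow} applies to $W(\cdot,\cdot,\theta)$ for each $\theta$, with the same $\eta$. The sets of $\theta$ for which \eqref{grow} holds with $c=1/l$ are closed, increase with $l$, and cover $\T$. One of them has measure at least $\pi$. Hence for some $c>0$ and all large $s$,
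\[
\int_\T\int_{cs^2}^\infty\rho\,|\wh W(s,\rho,\theta)|^2\,d\rho\,d\theta\ge\pi\eta^2 .
\]
By \eqref{radial}, the same integral with $F(t)$ in place of $W(s)$, and $s=\log t$, is the left side of \eqref{cascade}. It is therefore at least $\eta^2$ for large $t$, and \eqref{cascade} follows after decreasing $c$.

It remains to show that the initial data of such solutions are dense in $\mathcal O$. By Lemma \ref{LemDense} it suffices to approximate a Schwartz function $u_0\in\mathcal O$. Let $u$ be its solution. If $\e_*\le\e_{m+2}$, Theorem \ref{Th2}(i) provides $W_0\in X^{m+2}$ with $\|W_0\|_Z\le K\e_*$ and
\[
\|F(t)-\Sigma(\log t)W_0\|_{L^2}=O(t^{-\gamma_{m+2}}).
\]
Choose $W_0^{(j)}\in\mathcal P$ converging to $W_0$ in $X^{m+2}$. By \eqref{emb2} we may assume $\|W_0^{(j)}\|_Z\le\kappa:=2K\e_*$. For small $\e_*$, Proposition \ref{PropWO} applies with $m+1$ in place of $m$, and with $B$ and $n_0$ independent of $j$. Put $T=T_{n_0}$. We obtain solutions $u^{(j)}$ on $[T,\infty)$ such that, uniformly in $j$,
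\[
\|u^{(j)}(t)\|_{L^\infty}\le2C_0\kappa(1+t)^{-1/2},\qquad\|F^{(j)}(t)-\Sigma(\log t)W_0^{(j)}\|_{X^{m+1}}=O(t^{-\gamma_{m+1}}).
\]
In particular $F^{(j)}(T)$ is bounded in $X^{m+1}$. By \eqref{Lip} and \eqref{Szb}, for every $t\ge T$,
\[
\|F^{(j)}(T)-F(T)\|_{L^2}\le C'\,t^{C\kappa^2}\big(t^{-\gamma_{m+2}}+\|W_0^{(j)}-W_0\|_{L^2}\big),
\]
where $C$ is absolute and $C'$ is independent of $j$ and $t$. We take $\e_*$ so small that $C\kappa^2<\gamma_{m+2}$. Letting first $j\to\infty$ and then $t\to\infty$ shows that $u^{(j)}(T)\to u(T)$ in $L^2$, and hence in $H^m$ by interpolation.

By continuous dependence, for large $j$ the solution $u^{(j)}$ extends to $[0,T]$, and $u^{(j)}\to u$ in $C([0,T];H^m)$. In view of \eqref{decay}, it satisfies the hypothesis of Lemma \ref{LemEn} on $[0,T]$ with constant $1$. So $u^{(j)}(0)$ is bounded in $X^{m+1}$ by \eqref{En}. Then \eqref{interp} gives $u^{(j)}(0)\to u_0$ in $X^m$. Each $u^{(j)}$ satisfies \eqref{cascade}, which proves the density.

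Finally, \eqref{cascade} implies $\|u(t)\|_{H^\sigma}^2\ge c\,\big(c(\log t)^2\big)^{2\sigma-1}$ for $\sigma>1/2$ and large $t$. \qed

\subsection{Proof of part (ii)}
For rational $\sigma\in(1/2,m]$, rational $\beta<2\sigma-1$ and an integer $k\ge3$, let
\[
\mathcal O_{\sigma,\beta,k}:=\big\{u_0\in\mathcal O:\ \|u(t)\|_{H^\sigma}>k(\log t)^\beta\ \text{ for some }t>k\big\}.
\]
This set is open by continuous dependence in $H^m$, and it is dense by part (i). As an open subset of a Banach space, $\mathcal O$ is a Baire space. The intersection of these countably many sets is therefore a dense $G_\delta$. On it, \eqref{generic} holds for all rational pairs. Given a real pair $(\sigma,\beta)$ as in \eqref{generic}, choose rationals $\sigma'\in(1/2,\sigma]$ and $\beta'\in(\beta,2\sigma'-1)$. The statement for $(\sigma',\beta')$ implies the one for $(\sigma,\beta)$. \qed

\end{document}
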